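\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbK}{{\mathbb K}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\hgt}{\operatorname{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\heading}[1]{\par\vspace{5mm}\noindent{\bf #1}\par\nopagebreak\vspace{3mm}}

\begin{document}
\baselineskip=17pt

\begin{center}
{\bf Lucas sequences and the Moore bound\\
for geometries and irregular graphs}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{quote}
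\small
{\sc Abstract.}
The Moore bound $M$ is a lower bound for the number of points of a
geometry with given degrees and no short cycles. Feit and Higman showed
that generalized polygons, which attain it, have bounded girth. We prove
a stable form of their theorem: for large girth the bound is missed by a
power of $M$. The same holds when only the average degrees are
prescribed, which improves the bounds of Alon, Hoory and Linial and of
Hoory. The proof rests on a new inequality for the distribution of Weil
numbers $\al$ for which $(\al/\overline{\al})^{k}$ is very close to $1$
at nearly all conjugates.
\end{quote}

\heading{1. Introduction}

By a {\it geometry} we mean a finite non-empty bipartite graph. The
vertices on its two sides are called {\it points} and {\it lines}, and
$P$ denotes the number of points. The geometry has {\it order} $(s,t)$
if every line has degree $s+1$ and every point has degree $t+1$.
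Exchanging the sides if necessary, and leaving out unions of cycles, we
always assume that $1 \leq s \leq t$ and $t \geq 2$.

If a geometry of order $(s,t)$ has girth at least $2n$, then counting
the points near one edge gives the {\it Moore bound}
\begin{equation}
\label{eq:moore}
P \geq M = M(s,t,n)
= \sum_{i=0}^{n-1} s^{\lceil i/2 \rceil} t^{\lfloor i/2 \rfloor}.
\end{equation}
The difference $P-M$ is the {\it excess}. A graph of girth $n$ becomes a
geometry of girth $2n$ when its edges are taken as the lines, so the
case $s=1$ is the usual Moore bound for graphs of degree $t+1$. Alon,
Hoory and Linial \cite{AHL} proved that the bound for graphs remains
true when only the average degree is given, and Hoory \cite{Hoory}
extended this to geometries.

For even $n$, equality in (\ref{eq:moore}) characterizes the generalized
$n$-gons, and Feit and Higman \cite{FH} showed that it forces
$n \leq 12$. For odd $n$, equality again forces $n$ to be bounded. This
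is due to Bannai and Ito \cite{BI1} and Damerell \cite{Dam} for graphs
and to Damerell and Georgiacodis \cite{DG} in general.

It is an old problem to decide whether these theorems are stable, that
is, whether the excess must be large when $n$ is large; see the survey
\cite{EJ}. Particular small values of the excess were treated by Bannai
and Ito \cite{BI2}, by Biggs and Ito \cite{BiI} and by Filipovski,
Ramos-Rivera and Jajcay \cite{FRJ}. Recently Garbe \cite{Garbe} obtained
lower bounds which grow with the degree for graphs of girth $7$ and
$11$. We have found no published lower bound for the excess which tends
to infinity with $n$. Our main result gives one which is exponential in
$n$, for every order, and which does not require regularity. Put
\begin{displaymath}
\kappa(t) = \frac{t-1}{3t+1}, \qquad \mbox{so that} \qquad
\frac{1}{7} \leq \kappa(t) < \frac{1}{3}.
\end{displaymath}

\begin{theorem}
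\label{thm:one}
Let $\ep>0$, and let $s$ and $t$ be integers with $1 \leq s \leq t$ and
$t \geq 2$. A geometry of girth at least $2n$ satisfies
\begin{displaymath}
P \geq M + M^{\kappa(t)-\ep}, \qquad M=M(s,t,n),
\end{displaymath}
in each of the following cases.

\noindent
{\rm (i)} It has order $(s,t)$, and either $n$ is even and
$n \geq C_{1}$, or $n$ is odd and $n \geq C_{1} \log t$. Here $C_{1}$
depends only on $\ep$.

\noindent
{\rm (ii)} All its degrees are at least $2$, the lines have average
degree at least $s+1$, the points have average degree at least $t+1$,
and $n \geq C_{2}$. Here $C_{2}$ depends only on $\ep$ and $t$.
\end{theorem}

Let $d \geq 3$ be an integer. Deleting a vertex of degree at most $1$
from a graph of average degree at least $d$ does not lower the average
degree. Hence part (ii) shows that {\it every} graph of average degree
at least $d$ and sufficiently large girth $n$ has at least
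\begin{displaymath}
M + M^{\frac{d-2}{3d-2}-\ep}
\end{displaymath}
vertices, where $M=M(1,d-1,n)$. The gain is additive: we do not improve
the Moore bound by a constant factor. We do not claim that the exponent
is best possible, and we have not computed $C_{1}$ or $C_{2}$.

As in the classical proofs, we study eigenvalues. Write $q=st$. To each
eigenvalue $\la$ of a suitable integer matrix we attach the roots $\al$
and $\be$ of $X^{2}-\la X+q$ and the {\it Lucas sequence}
\begin{displaymath}
u_{k}(\la) = \frac{\al^{k}-\be^{k}}{\al-\be}.
\end{displaymath}
If $n=2k$ and the excess is small, then $u_{k}(\la)$ is abnormally small
for most $\la$, and so $\al/\be$ is extremely close to a $k$-th root of
unity. The same situation arises in the work of Schinzel \cite{Sch} and
Stewart \cite{Ste} on primitive divisors, where linear forms in
logarithms exclude it. Those estimates do not help here, since the
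degree of $\la$ may be exponential in $k$. On the other hand, nearly all
the conjugates of $\la$ have the same property, and the limiting
distribution of the eigenvalues is known and is not the uniform one.
(Conjugacy is also played against the distribution of eigenvalues in the
proof of the Bannai--Ito conjecture \cite{BDKM}.) Our second theorem,
which has no condition on degrees, shows that these two facts are
incompatible.

We regard $\overline{\bbQ}$ as a subfield of $\bbC$ and write $\hgt$ for
the absolute logarithmic height. Integrals and densities refer to the
uniform probability measure on the unit circle.

\begin{theorem}
\label{thm:two}
Let $\tau>0$ and let $\rho$ be a continuous, non-constant probability
density on the unit circle. Suppose that, for each $k$ in an infinite
set of positive integers, we are given an integer $q=q_{k} \geq 2$ and a
finitely supported probability measure on pairs $(\al,\zeta)$ of
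non-zero algebraic numbers which is invariant under
${\rm Gal}(\overline{\bbQ}/\bbQ)$. Put $\be=q/\al$ and
$\de=(\al/\be)^{k}\zeta$, and assume that, as $k \rightarrow \infty$:

\noindent
{\rm (a)} on the support, $\al$ and $\be$ are algebraic integers,
$1 \leq |\al| \leq q$, and $\hgt(\zeta)=o(k)$ uniformly;

\noindent
{\rm (b)} with probability tending to $1$, we have $|\al|=\sqrt{q}$ and
$|\de-1| \leq q^{-\tau k/2}$;

\noindent
{\rm (c)} the distribution of $\al/|\al|$ converges weakly to the
measure with density $\rho$.

\noindent
Then
\begin{displaymath}
\tau \int \rho^{2} \leq 1.
\end{displaymath}
\end{theorem}

Liouville's inequality, applied to $\de-1$ when this is non-zero,
corresponds to the bound $\tau \leq 1$, and the theorem improves on it
by the factor $\int \rho^{2}>1$. The proof uses an interpolation
determinant in the sense of Laurent \cite{Lau}, formed from a bounded
number of the pairs $(\al,\zeta)$. Its monomials lie in a long thin
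strip, a device which also occurs in Pasten's recent work on the $abc$
conjecture \cite{Pas}, following R.~Zhang. The zero estimate is a
Wronskian argument of the kind used by Dyson \cite{Dys}.

\heading{2. Preliminary Lemmas to Theorem~\ref{thm:two}}

We begin by disposing of the case in which many pairs give the same
value of $\de$.

\begin{lemma}
\label{lem:bilu}
Let $\xi_{1},\xi_{2},\ldots$ be non-zero algebraic numbers whose heights
tend to $0$ and whose degrees tend to infinity, and let $j$ be a
non-zero integer. Then the mean of $(\xi/|\xi|)^{j}$ over the conjugates
$\xi$ of $\xi_{i}$ tends to $0$.
\end{lemma}

\begin{proof}
This is a special case of Bilu's equidistribution theorem
\cite[Theorem 1.1]{Bilu}.
\end{proof}

\begin{lemma}
\label{lem:atoms}
It suffices to prove Theorem~\ref{thm:two} under the further assumption

\noindent
{\rm (d)} the largest probability of a single value of $\al$, and the
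largest probability of a single value of $\de$, both tend to $0$.
\end{lemma}

\begin{proof}
Let $a_{k}$ be the largest probability of a value of $\al$. By (c),
$a_{k} \rightarrow 0$. Call a value of $\de$ {\it heavy} if its
probability $p(\de)$ is at least $\sqrt{a_{k}}$. The set of heavy values
is Galois invariant. After passing to a subsequence, we may suppose that
its probability tends to a limit $p$.

Choose $(\al,\zeta)$ at random, and then choose $(\al',\zeta')$
according to the measure conditioned on having the same value of $\de$.
The quotient $\xi=\al/\al'$ satisfies $\xi^{2k}=\zeta'/\zeta$, so
$\hgt(\xi) \rightarrow 0$ uniformly. Restricted to the event that $\de$
is heavy, the distribution of $\xi$ is Galois invariant and gives mass
at most $a_{k}/\sqrt{a_{k}}$ to each value. There are only finitely many
algebraic numbers of bounded degree and height, so the mass of those
$\xi$ whose degree is below any fixed bound tends to $0$. By
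Lemma~\ref{lem:bilu}, the integral of $(\xi/|\xi|)^{j}$ over this event
tends to $0$ for each $j \neq 0$.

This integral equals $\sum p(\de)|c_{j}(\de)|^{2}$, where the sum is
over the heavy values and $c_{j}(\de)$ is the conditional mean of
$(\al/|\al|)^{j}$. By Cauchy's inequality,
$\sum p(\de)c_{j}(\de) \rightarrow 0$. Thus the heavy values contribute
the constant density $p$ to the limit in (c), and the others contribute
$\rho-p$. Since $\rho$ is not constant, $p<1$.

Now condition on $\de$ not being heavy. The new measures satisfy
(a)--(d), with $\rho$ replaced by $\rho_{1}=(\rho-p)/(1-p)$. As
$\rho_{1}-1=(\rho-1)/(1-p)$, we have
$\int \rho_{1}^{2} \geq \int \rho^{2}$.
\end{proof}

\vspace{3mm}

\noindent
{\bf Notation.} Let $K,L,E,N$ be positive integers with $K$ even and
$N>L$. Put
\begin{displaymath}
D=KLE, \qquad T=E+\left\lceil \frac{D}{N-L} \right\rceil, \qquad
j(u,l)=u+K(E-1-l).
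\end{displaymath}
Given non-zero complex numbers $z_{i},\zeta_{i}$ $(1 \leq i \leq N)$,
let $\cM$ be the matrix with entries
\begin{displaymath}
\binom{j(u,l)}{\nu} z_{i}^{u} \zeta_{i}^{l}.
\end{displaymath}
Its rows are indexed by $(i,\nu)$ with $1 \leq i \leq N$ and
$0 \leq \nu<T$, and its $D$ columns by $(u,l)$ with $0 \leq u<KL$ and
$0 \leq l<E$. We write $\de_{i}=z_{i}^{K}\zeta_{i}$. If the row
$(i,\nu)$ is multiplied by $z_{i}^{K(E-1)}$, its entries become
\begin{equation}
\label{eq:entries}
\binom{j(u,l)}{\nu} z_{i}^{j(u,l)} \de_{i}^{l}.
\end{equation}

\begin{lemma}
\label{lem:zero}
If the $z_{i}$ are distinct and the $\de_{i}$ are distinct, then $\cM$
has rank $D$.
\end{lemma}

\begin{proof}
Suppose not. By (\ref{eq:entries}), there are polynomials
$g_{0},\ldots,g_{E-1}$ of degree less than $KL$, not all zero, such
that, with $f_{l}(X)=X^{K(E-1-l)}g_{l}(X)$, the polynomial
\begin{displaymath}
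F_{i}(X)=\sum_{l=0}^{E-1} \de_{i}^{l} f_{l}(X)
\end{displaymath}
vanishes to order at least $T$ at $z_{i}$ for each $i$.

If $F_{i}$ is identically zero, then the irreducible polynomial
$X^{K}Z-\de_{i}$ divides $\sum_{l} g_{l}(X)Z^{l}$. Comparing degrees in
$X$, we see that this happens for fewer than $L$ values of $i$.

Choose from among the $f_{l}$ a basis of the space which they span, say
with $r \leq E$ elements. Let $W$ be the Wronskian of this basis with
respect to the operator $X\,d/dX$. It is non-zero. Since the operator
sends each monomial to a multiple of itself, $W$ is a power of $X$ times
a polynomial of degree at most $r(KL-1)<D$.

A non-zero $F_{i}$ belongs to some basis of the same space, and a change
of basis multiplies $W$ by a non-zero constant. So $W$ vanishes to order
at least $T-E$ at each of at least $N-L$ non-zero points. This is
impossible, because $(N-L)(T-E) \geq D$.
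\end{proof}

\vspace{3mm}

For the rest of this section we fix a set of $D$ rows and let $T_{i}$ be
the number of them with first index $i$, so that $\sum T_{i}=D$. The
corresponding minor of $\cM$ is denoted by $\Delta(z,\zeta)$. We first
bound it from below.

\begin{lemma}
\label{lem:lower}
Let $q \geq 2$ be an integer, and let $\al_{i},\zeta_{i}$ be non-zero
elements of a number field $\bbK$ such that $\al_{i}$ and $q/\al_{i}$
are algebraic integers. For each embedding
$\sigma:\bbK \rightarrow \bbC$, put
$z_{i}^{\sigma}=\sigma(\al_{i})/\sqrt{q}$ and
$\Delta_{\sigma}=\Delta(z^{\sigma},\sigma(\zeta))$, and let $\av$ denote
the average over $\sigma$. If one of the $\Delta_{\sigma}$ is non-zero,
then
\begin{displaymath}
\av \log |\Delta_{\sigma}| \geq -\frac{DKL}{8}\log q
+\frac{KL}{2}\sum_{i=1}^{N} T_{i} \av \log |z_{i}^{\sigma}|
-DE\max_{i} \hgt(\zeta_{i}).
\end{displaymath}
\end{lemma}

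\begin{proof}
Put $\Delta_{0}=\Delta(\al,\zeta) \in \bbK$ and let $2a$ be the sum of
$u$ over all the columns. Then
$\sigma(\Delta_{0})=q^{a}\Delta_{\sigma}$, so $\Delta_{0} \neq 0$.

Let $v$ run through the finite places of $\bbK$, normalized so that the
product formula reads $\sum_{v} \log |x|_{v}=-\av \log |\sigma(x)|$. Put
$b_{v}=-\log |q|_{v}$ and $y_{i,v}=\log |\al_{i}|_{v}+b_{v}/2$. Then
\begin{displaymath}
|y_{i,v}| \leq \frac{b_{v}}{2}, \qquad \sum_{v} b_{v}=\log q, \qquad
\sum_{v} y_{i,v}=-\av \log |z_{i}^{\sigma}|.
\end{displaymath}
In each term of the expansion of $\Delta_{0}$, write
\begin{displaymath}
u \log |\al_{i}|_{v} = -\frac{ub_{v}}{2}+\frac{KL}{2}y_{i,v}
+\left( u-\frac{KL}{2} \right) y_{i,v}.
\end{displaymath}
The sum of $|u-KL/2|$ over all the columns is $DKL/4$, and the binomial
coefficients are integers. Hence
\begin{displaymath}
\log |\Delta_{0}|_{v} \leq -ab_{v}+\frac{KL}{2}\sum_{i} T_{i}y_{i,v}
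+\frac{DKL}{8}b_{v}+E\sum_{i} T_{i}\log^{+}|\zeta_{i}|_{v}.
\end{displaymath}
Now sum over $v$. The left-hand side gives
$-a\log q-\av \log |\Delta_{\sigma}|$, and the lemma follows.
\end{proof}

\vspace{3mm}

The upper bound is where $\int \rho^{2}$ enters. On a short arc of the
unit circle, a polynomial of degree slightly less than $m$ is almost
determined by its values at the $m$-th roots of unity near that arc. An
arc which contains more than its share of the $z_{i}$ must therefore
contribute high powers of $\de_{i}-1$ to the determinant.

\begin{lemma}
\label{lem:upper}
Let $\rho \geq 0$ be a continuous function on the unit circle and let
$\ep,U>0$. Let $0<\theta<1$ be such that $|\rho(z)-\rho(\om)| \leq \ep$
whenever $|z|=|\om|=1$ and $|z+\om| \geq 2\theta$. Suppose that
$L \geq 1/\ep$ and $N \geq 1/(1-\theta)$, and that $R$ and $m$ are
positive integers with
\begin{displaymath}
R \log \frac{2}{1+\theta} \geq UL \max \rho, \qquad m \geq K(E+L)+R.
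\end{displaymath}
If $|z_{i}|=1$ and $|\de_{i}-1| \leq e^{-U}$ for all $i$, then
\begin{displaymath}
\log |\Delta(z,\zeta)| \leq -UL\sum_{i=1}^{N} T_{i}\rho(z_{i})
+\frac{UL^{2}}{2}\sum_{\om^{m}=1} (\rho(\om)+2\ep)^{2}+D\eta,
\end{displaymath}
where $\eta=T\log N+4m/N+E\log 2+\log (DEm)$.
\end{lemma}

\begin{proof}
As $|z_{i}|=1$, we may take the entries in the form (\ref{eq:entries}).
For $\om^{m}=1$ and $x \neq 0$, put
\begin{displaymath}
\Psi_{\om}(x)={\left( \frac{x+\om}{2x} \right)}^{R}
\frac{1}{m}\sum_{a=0}^{m-1} {\left( \frac{x}{\om} \right)}^{a}.
\end{displaymath}
Let $j=j(u,l)$. The polynomial $X^{j}((x+X)/(2x))^{R}$ has degree less
than $m$. Interpolating it at the $m$-th roots of unity and then putting
$X=x$, we find that $x^{j}=\sum_{\om} \om^{j}\Psi_{\om}(x)$. Let
$\psi(i,\nu,\om)$ be the coefficient of $w^{\nu}$ in the Taylor series
of $\Psi_{\om}(z_{i}(1+w))$. Then
\begin{equation}
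\label{eq:expand}
\binom{j}{\nu} z_{i}^{j}\de_{i}^{l}
=\sum_{r=0}^{E-1} \sum_{\om^{m}=1}
(\de_{i}-1)^{r}\psi(i,\nu,\om) \cdot \binom{l}{r}\om^{j}.
\end{equation}

Cauchy's inequality on the circle $|w|=1/N$ gives
\begin{displaymath}
|\psi(i,\nu,\om)| \leq N^{T}
{\left( \frac{|z_{i}+\om|+1/N}{2(1-1/N)} \right)}^{R}
{\left( 1+\frac{1}{N} \right)}^{m}.
\end{displaymath}
Since $N \geq 2$ and $R \leq m$, this is at most $N^{T}e^{4m/N}$. If
$|z_{i}+\om|<2\theta$, the same bound holds with the additional factor
$((1+\theta)/2)^{R} \leq e^{-UL\rho(z_{i})}$. If instead
$|z_{i}+\om| \geq 2\theta$, then $\rho(z_{i}) \leq \rho(\om)+\ep$. So in
both cases
\begin{equation}
\label{eq:coeff}
\begin{split}
\log \left| (\de_{i}-1)^{r}\psi(i,\nu,\om) \right|
\leq {} & T\log N+\frac{4m}{N}-UL\rho(z_{i}) \\
& +U\max \left( 0,L(\rho(\om)+\ep)-r \right).
\end{split}
\end{equation}

By (\ref{eq:expand}), each row is a linear combination of $Em$ fixed
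vectors, indexed by $(r,\om)$, whose entries have absolute value at most
$2^{E}$. Expand the determinant by multilinearity. There are at most
$(Em)^{D}$ terms. Each is a product of $D$ of the coefficients in
(\ref{eq:coeff}) and a determinant of absolute value at most
$D^{D}2^{ED}$, and it vanishes unless the $D$ pairs $(r,\om)$ are
distinct. For distinct pairs, the sum of the maxima in (\ref{eq:coeff})
is at most
\begin{displaymath}
\sum_{\om^{m}=1} \sum_{r \geq 0} \max \left( 0,L(\rho(\om)+\ep)-r \right)
\leq \frac{1}{2}\sum_{\om^{m}=1} {\left( L(\rho(\om)+\ep)+1 \right)}^{2}.
\end{displaymath}
As $L\ep \geq 1$, this proves the lemma.
\end{proof}

\heading{3. Proof of Theorem~\ref{thm:two}}

By Lemma~\ref{lem:atoms}, we may assume (d). Put $I=\int \rho^{2}$, fix
$0<\ep<1$ and take $\theta$ as in Lemma~\ref{lem:upper}. Next fix an
integer $L \geq 1/\ep$ with $L\log (2/(1+\theta)) \geq \tau \max \rho$,
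and then an integer $N \geq \max (2L,1/(1-\theta))$ with
\begin{displaymath}
\frac{32L^{3}(\log N+6)}{N} \leq \ep.
\end{displaymath}
These numbers do not depend on $k$, and the symbols $o$ and $O$ below
refer to $k \rightarrow \infty$. Let $g=\lceil \log q \rceil \leq 2\log q$
and set
\begin{displaymath}
K=2k, \quad E=L^{3}g, \quad R=KL^{2}g, \quad m=K(L^{3}+2L^{2})g, \quad
U=\frac{\tau K\log q}{4}.
\end{displaymath}
The conditions on the parameters in Lemma~\ref{lem:upper} are satisfied.
With $\Omega=(DKL\log q)/8$, we have
\begin{equation}
\label{eq:sizes}
ULD=2\tau\Omega, \qquad Lm \leq (1+2\ep)D, \qquad
D\eta \leq (\ep+o(1))\Omega.
\end{equation}
For the last inequality, note that $T \leq E+1+2D/N$ and $m \leq 3D$, so
that $\eta \leq (2\log N+12)D/N+o(k\log q)$, and that
$D \leq 2KL^{4}\log q$.

We now choose the pairs. Call a pair $(\al,\zeta)$ {\it good} if it
satisfies the two conditions in (b). For each pair in the support,
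consider the proportion of its conjugates which are not good, and the
mean of $\rho(\al/|\al|)$ over its conjugates. By Galois invariance and
(b) and (c), the expected values of these two quantities tend to $0$ and
to $I$ respectively. So the first is $o(1)$ outside a set of probability
$o(1)$. The second never exceeds $\max \rho$, so for large $k$ it is at
least $I-\ep$ with probability at least $\ep/(2\max \rho)$. By (d), we
can therefore choose, one after another, pairs $(\al_{i},\zeta_{i})$ for
$1 \leq i \leq N$ which have both these properties and for which the
$\al_{i}$ are distinct and the $\de_{i}$ are distinct.

Put $z_{i}=\al_{i}/\sqrt{q}$. Since $\al_{i}/\be_{i}=z_{i}^{2}$, we have
$\de_{i}=z_{i}^{K}\zeta_{i}$, as in Section~2. By Lemma~\ref{lem:zero},
we can select $D$ rows with $\Delta(z,\zeta) \neq 0$. Let $\bbK$ be the
field generated by all the $\al_{i}$ and $\zeta_{i}$, and use the
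notation of Lemma~\ref{lem:lower}. As $N$ is fixed, all but a proportion
$o(1)$ of the embeddings $\sigma$ send every one of our pairs to a good
pair. We call these embeddings good too.

We have $\log |z_{i}^{\sigma}|=0$ for good $\sigma$ and
$| \log |z_{i}^{\sigma}| | \leq (\log q)/2$ for all $\sigma$. Also
$DE\max \hgt(\zeta_{i})=o(\Omega)$ by (a). So Lemma~\ref{lem:lower}
gives
\begin{equation}
\label{eq:low}
\av \log |\Delta_{\sigma}| \geq -(1+o(1))\Omega.
\end{equation}

For good $\sigma$, Lemma~\ref{lem:upper} and (\ref{eq:sizes}) give
\begin{displaymath}
\frac{\log |\Delta_{\sigma}|}{\Omega} \leq
-\frac{2\tau}{D}\sum_{i=1}^{N} T_{i}\rho(z_{i}^{\sigma})
+\tau(1+2\ep)\int (\rho+2\ep)^{2}+\ep+o(1).
\end{displaymath}
For the other $\sigma$, we estimate the entries of $\cM$ directly, using
$\binom{j}{\nu} \leq N^{T}(1+1/N)^{m}$ and
$|z_{i}^{\sigma}| \leq \sqrt{q}$. This shows that
\begin{displaymath}
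\log |\Delta_{\sigma}| \leq D\eta+4\Omega
+E\sum_{i=1}^{N} T_{i}\log^{+}|\sigma(\zeta_{i})|.
\end{displaymath}
The average of the last term over all $\sigma$ is at most
$DE\max \hgt(\zeta_{i})$. Hence the embeddings which are not good
contribute at most $o(\Omega)$ to $\av \log |\Delta_{\sigma}|$.

For each $i$, the mean of $\rho(z_{i}^{\sigma})$ over the good
embeddings is at least $I-\ep-o(1)$. Comparing with (\ref{eq:low}) and
letting $k \rightarrow \infty$, we obtain
\begin{displaymath}
-1 \leq -2\tau(I-\ep)+\tau(1+2\ep)\int (\rho+2\ep)^{2}+\ep.
\end{displaymath}
Letting $\ep \rightarrow 0$ gives $\tau I \leq 1$, as required.

\heading{4. Preliminary Lemmas to Theorem~\ref{thm:one}}

In order to treat irregular geometries later, we allow a few edges to
violate the girth condition.

\vspace{3mm}

\noindent
{\bf Notation.} A {\it marked geometry} with parameters $s,t,n$ is a
geometry of order $(s,t)$, possibly with multiple edges, which has
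$P \geq M=M(s,t,n)$ points and in which $f$ edges are marked, in such a
way that the unmarked edges form a graph of girth at least $2n$.

We assume that $n \geq 3$ and put $q=st$ and $k=\lfloor n/2 \rfloor$.
Then
\begin{equation}
\label{eq:msize}
q^{k-1} \leq M \leq nq^{k}.
\end{equation}
Let $A$ be the point--line incidence matrix and let
$C=AA^{\top}-(s+t){\rm Id}$. The eigenvalues of $AA^{\top}$ lie in
$[0,(s+1)(t+1)]$. So the $P$ eigenvalues $\la$ of $C$, which we always
count with multiplicity, are algebraic integers with
$|\la| \leq q+1$. The roots $\al$ and $\be$ of $X^{2}-\la X+q$ are
therefore algebraic integers with absolute values in $[1,q]$, and
\begin{equation}
\label{eq:norm}
(\al+s)(\be+s)=s(\la+s+t).
\end{equation}
For $\la \neq -s-t$ we put $\de=(\al/\be)^{k}\zeta$, where
\begin{displaymath}
\zeta = \left\{ \begin{array}{ll}
1 & \mbox{if $n$ is even,} \\
(\al+s)/(\be+s) & \mbox{if $n$ is odd.}
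\end{array} \right.
\end{displaymath}
The $u_{i}$ are the polynomials defined by
$(1-\la x+qx^{2})^{-1}=\sum_{i \geq 0} u_{i+1}(\la)x^{i}$.

All our walks are non-backtracking, that is, they never use the same
edge twice in succession. Let $W_{i}$ be the matrix which counts the
walks of length $i$ from points to points if $i$ is even, and from
points to lines if $i$ is odd.

\vspace{3mm}

The following identities are classical.

\begin{lemma}
\label{lem:walks}
As formal power series,
\begin{eqnarray*}
\sum_{i \geq 0} W_{2i}x^{i} & = & (1-x)(1+sx){(1-Cx+qx^{2})}^{-1}, \\
\sum_{i \geq 0} W_{2i+1}x^{i} & = & (1-x){(1-Cx+qx^{2})}^{-1}A.
\end{eqnarray*}
\end{lemma}

\begin{proof}
Call the two series $\cE$ and $\cO$. We have $W_{0}={\rm Id}$, $W_{1}=A$
and $W_{1}A^{\top}=W_{2}+(t+1){\rm Id}$. For $i \geq 1$, extending a
walk by an arbitrary edge shows that
\begin{displaymath}
W_{2i}A=W_{2i+1}+sW_{2i-1}, \qquad W_{2i+1}A^{\top}=W_{2i+2}+tW_{2i}.
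\end{displaymath}
Thus $\cE A=(1+sx)\cO$ and $x\cO A^{\top}=(1+tx)\cE-(1-x){\rm Id}$.
Eliminating $\cO$ gives the first formula, and the second follows.
\end{proof}

\vspace{3mm}

Next we show that a small excess forces $\de$ to be close to $1$.

\begin{lemma}
\label{lem:small}
Suppose that a marked geometry satisfies $P-M+f \leq Y$, where $Y>0$.
With at most $n^{2}Y+1+P/n$ exceptions, the eigenvalues with
$|\la|<2\sqrt{q}$ satisfy
\begin{displaymath}
|\de-1|^{2} \leq 4n^{3}q^{2-k}Y,
\end{displaymath}
for either choice of the root $\al$.
\end{lemma}

\begin{proof}
Let $S=W_{n-1}+W_{n-3}+\cdots$. This matrix has $P$ rows and at most
$qP$ columns, and each column has sum $M$. By Lemma~\ref{lem:walks},
\begin{displaymath}
S = \left\{ \begin{array}{ll}
u_{k}(C)A & \mbox{if $n$ is even,} \\
u_{k+1}(C)+su_{k}(C) & \mbox{if $n$ is odd.}
\end{array} \right.
\end{displaymath}
Its singular values are accordingly the numbers
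$\sqrt{\la+s+t}\,|u_{k}(\la)|$ or $|u_{k+1}(\la)+su_{k}(\la)|$.

Write $S=S_{0}+S_{1}$, where $S_{0}$ counts the walks which use no
marked edge. By the girth condition, the entries of $S_{0}$ are $0$ or
$1$. Sort the other walks by their length, their first marked edge and
the position of that edge. There are at most $n^{2}f$ classes. Each
class contains at most $q^{k}$ walks. It contributes a matrix of rank at
most $1$, because the parts of the walk before and after the marked edge
can be chosen independently. So $S_{1}$ has rank at most $n^{2}f$, and
the sum of its entries is at most $n^{2}fq^{k}$.

Let $J$ be the all-one matrix of the same shape. By (\ref{eq:msize}),
the number of ones in $J-S_{0}$ is at most
\begin{displaymath}
qP(P-M)+n^{2}fq^{k} \leq n^{2}qPY.
\end{displaymath}
This number is the sum of the squares of the singular values of
$J-S_{0}$. So at most $P/n$ of them exceed $y=(n^{3}qY)^{1/2}$. As
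$S=(J+S_{1})-(J-S_{0})$ and $J+S_{1}$ has rank at most $n^{2}Y+1$, at
most $n^{2}Y+1+P/n$ singular values of $S$ exceed $y$.

Now let $|\la|<2\sqrt{q}$ and suppose that the corresponding singular
value is at most $y$. Then $\be=\overline{\al}$, so $|\be|=\sqrt{q}$ and
$|\al-\be| \leq 2|\be+s|$. For even $n$, (\ref{eq:norm}) gives
\begin{displaymath}
q^{k/2}|\de-1|=|\al-\be|\,|u_{k}(\la)|
\leq 2\sqrt{s(\la+s+t)}\,|u_{k}(\la)| \leq 2\sqrt{s}\,y.
\end{displaymath}
For odd $n$,
\begin{displaymath}
q^{k/2}|\de-1|=\frac{|\al-\be|}{|\be+s|}\,|u_{k+1}(\la)+su_{k}(\la)|
\leq 2y.
\end{displaymath}
The lemma follows, since $s \leq q$.
\end{proof}

\vspace{3mm}

For fixed $s$ and $t$, the limiting distribution of the eigenvalues is
the spectral measure of a tree; see McKay \cite{McK} and Godsil and
Mohar \cite{GM}. We need to let $s$ and $t$ vary.

\begin{lemma}
\label{lem:limit}
Consider a sequence of marked geometries with $n \rightarrow \infty$ and
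$f \leq M^{1/3}$, in which $1/\sqrt{st} \rightarrow a$ and
$\sqrt{s/t} \rightarrow b$. Choose an eigenvalue $\la$, and then a root
$\al$, uniformly at random. Then $|\la|<2\sqrt{q}$ with probability
tending to $1$, and the distribution of $\al/|\al|$ converges weakly to
a measure with a continuous, non-constant density $\rho$ satisfying
\begin{displaymath}
\int \rho^{2}=\frac{3+ab}{2(1+ab)}.
\end{displaymath}
\end{lemma}

\begin{proof}
We have $0 \leq a \leq 1/\sqrt{2}$ and $0 \leq b \leq 1$. The function
\begin{displaymath}
H(w)=\frac{1-w^{2}}{(1-aw)(1+bw)}=1+\sum_{j \geq 1} H_{j}w^{j}
\end{displaymath}
is holomorphic on a neighbourhood of the closed unit disc, since the
factor $1+w$ cancels if $b=1$. Let $\rho$ be its real part on the unit
circle. Then $\int \rho=1$, $\rho(1)=0$ and
$\int (w^{j}+w^{-j})\rho=H_{j}$ for $j \geq 1$. For $|w|=1$, the real
part of $(1-w^{2})(1-a\overline{w})(1+b\overline{w})$ is
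$(1+ab)|1-w^{2}|^{2}/2$. Hence $\rho=(1+ab)|H|^{2}/2 \geq 0$, and
\begin{displaymath}
\int \rho^{2}=\frac{1}{2}H(0)^{2}+\frac{1}{2}\int |H|^{2}
=\frac{1}{2}+\frac{1}{1+ab}.
\end{displaymath}

Fix $j \geq 1$. Once $n>j$, every closed walk of length $2j$ uses a
marked edge. So $\tr W_{2j} \leq 2jfq^{j}$, which is $o(P)$ by
(\ref{eq:msize}). Write $z=\al/\sqrt{q}$. Putting $x=w/\sqrt{q}$ in
Lemma~\ref{lem:walks} and taking traces, we see that the mean of
\begin{displaymath}
\frac{1-w^{2}}{1-\la w/\sqrt{q}+w^{2}}
=1+\sum_{j \geq 1} (z^{j}+z^{-j})w^{j}
\end{displaymath}
converges to $H(w)$ coefficient by coefficient.

Now $z^{j}+z^{-j}$ is a fixed polynomial of degree $j$ in
$\la/\sqrt{q}$. So the moments of $\la/\sqrt{q}$ converge to those of
$w+\overline{w}$, where $w$ has density $\rho$. The latter distribution
has compact support, so the method of moments gives weak convergence. It
also gives mass $1$ to the open interval $(-2,2)$, which proves the
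first assertion. The second follows, because $\rho(\overline{w})=\rho(w)$
and the two roots are equally likely.
\end{proof}

\vspace{3mm}

Lastly, we quote the precise form of Hoory's bound.

\begin{lemma}
\label{lem:hoory}
Suppose that a geometry of girth at least $2n$ has $m$ edges and that
all its degrees $d_{v}$ are at least $2$. Let $\Lambda_{0}$ and
$\Lambda_{1}$ be the products of $(d_{v}-1)^{d_{v}/m}$ over the points
and over the lines respectively. Then
\begin{displaymath}
P \geq \sum_{i=0}^{n-1}
\Lambda_{1}^{\lceil i/2 \rceil}\Lambda_{0}^{\lfloor i/2 \rfloor}.
\end{displaymath}
\end{lemma}

\begin{proof}
This is the main theorem of \cite{Hoory}.
\end{proof}

\heading{5. Proof of Theorem~\ref{thm:one}}

We may assume that $\ep<1/7$, so that $0<\kappa(t)-\ep<1/3$.

\heading{5.1. The case of constant degrees}

We prove that there is a constant $C_{1}=C_{1}(\ep)$ such that every
marked geometry satisfies
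\begin{equation}
\label{eq:marked}
P-M+f \geq M^{\kappa(t)-\ep},
\end{equation}
provided that $n \geq C_{1}$ if $n$ is even and $n \geq C_{1}\log t$ if
$n$ is odd. Part (i) is the case $f=0$.

If there is no such constant, then there is a sequence of marked
geometries violating (\ref{eq:marked}) in which $n$ increases to
infinity and has constant parity, and in which $\log t=o(n)$ if $n$ is
odd. Passing to a subsequence, we may assume that the limits $a$ and $b$
of Lemma~\ref{lem:limit} exist. Then $1/t \rightarrow ab$, so
$\kappa(t)$ tends to $\kappa=(1-ab)/(3+ab)$, and the density given by
that lemma satisfies
\begin{equation}
\label{eq:ltwo}
\int \rho^{2}=\frac{1}{1-\kappa}.
\end{equation}

Choose an eigenvalue $\la \neq -s-t$, and then a root $\al$, uniformly
at random, and form the pair $(\al,\zeta)$. Since $C$ is an integer
matrix, this defines a Galois invariant measure. As
$s+t \geq 2\sqrt{q}$, Lemma~\ref{lem:limit} shows that only $o(P)$
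eigenvalues have been left out. So condition (c) of
Theorem~\ref{thm:two} holds.

If $n$ is even, then $\hgt(\zeta)=0$. If $n$ is odd, then $\al+s$ and
$\be+s$ are algebraic integers whose conjugates have absolute value at
most $2q$, so $\hgt(\zeta) \leq 2\log (2q)=o(k)$. Thus (a) holds.

Finally, apply Lemma~\ref{lem:small} with $Y=M^{\kappa(t)-\ep}$. The
number of exceptions is $o(P)$. By Lemma~\ref{lem:limit} and
(\ref{eq:msize}), with probability tending to $1$ we have
$|\al|=\sqrt{q}$ and
\begin{displaymath}
|\de-1|^{2} \leq 4n^{4}q^{2}q^{-(1-\kappa(t)+\ep)k}.
\end{displaymath}
Therefore (b) holds with $\tau=1-\kappa+\ep/2$. But
Theorem~\ref{thm:two} and (\ref{eq:ltwo}) give $\tau \leq 1-\kappa$.
This contradiction proves (\ref{eq:marked}).

\heading{5.2. The case of average degrees}

Suppose that a geometry satisfies the hypotheses of (ii) and that
$P<M+Y$, where $Y=M^{\kappa(t)-\ep}$. We shall show that it is almost of
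order $(s,t)$ and turn it into a marked geometry. In this subsection $n$
is large and the implied constants depend only on $t$. We use the
notation of Lemma~\ref{lem:hoory}.

Let $(r,\Lambda)$ be $(t,\Lambda_{0})$ or $(s,\Lambda_{1})$, and let $v$
run over the points or the lines accordingly. The function
$\phi(x)=x\log ((x-1)/r)$ is strictly convex on $[2,\infty)$, with
$\phi(r+1)=0$ and $\phi'(r+1)>0$. So there is a $c_{r}>0$ such that
\begin{displaymath}
\phi(x) \geq \phi'(r+1)(x-r-1)+c_{r}|x-r-1|
\end{displaymath}
for all integers $x \geq 2$. Since the average of the $d_{v}$ is at
least $r+1$, summing over $v$ gives
\begin{equation}
\label{eq:convex}
m\log (\Lambda/r) \geq c_{r}\sum_{v} |d_{v}-r-1|.
\end{equation}

In particular $\Lambda_{0} \geq t$ and $\Lambda_{1} \geq s$, so each
term of the sum in Lemma~\ref{lem:hoory} is at least the corresponding
term in (\ref{eq:moore}). The last term in (\ref{eq:moore}) is at least
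$M/n$, and hence
\begin{displaymath}
Y>P-M \geq \frac{M}{n}
\left( \frac{\Lambda_{0}\Lambda_{1}}{st}-1 \right) \geq 0.
\end{displaymath}
Thus $\log (\Lambda/r) \leq nY/M$, which tends to $0$. Applied to the
points, (\ref{eq:convex}) now gives $c_{t}(m-(t+1)P) \leq mnY/M$, and so
$m=O(M)$. It follows that, on each side,
\begin{equation}
\label{eq:almost}
\sum_{v} |d_{v}-r-1|=O(nY).
\end{equation}

Let $Q$ be the number of lines, and let $z$ be the least integer with
$(s+1)z \geq P$ and $(t+1)z \geq Q$. By (\ref{eq:almost}), both $(t+1)P$
and $(s+1)Q$ are $m+O(nY)$. So by adding $O(nY)$ isolated vertices we
obtain $P'=(s+1)z$ points and $(t+1)z$ lines. Next delete $O(nY)$ edges
so that no point has degree above $t+1$ and no line has degree above
$s+1$. The total shortfall from these degrees is now the same on the two
sides, and is $O(nY)$. Make it up by adding new edges, allowing multiple
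edges, and mark the new edges.

The result is a marked geometry with parameters $s,t,n$, with
$P' \geq M$ and
\begin{displaymath}
P'-M+f=O(nY).
\end{displaymath}
For $n$ sufficiently large in terms of $\ep$ and $t$, this contradicts
(\ref{eq:marked}) with $\ep/2$ in place of $\ep$. This proves part (ii)
and completes the proof of Theorem~\ref{thm:one}.

\end{document}
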